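\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{alg}[prop]{Algorithm}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Optimal Boundary Regularity of Equidecompositions]{Optimal Boundary Regularity in Tarski's Circle Squaring Problem and in Hilbert's Third Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular the pieces can be in two classical dissection problems. A disk can be partitioned into finitely many Borel pieces which can be moved rigidly to form a square, and whose boundaries have $r$-neighborhoods of area $O(r|\log r|^4)$. The boundaries thus have the least possible Minkowski dimension, one, and the characteristic functions of the pieces lie in $W^{s,p}$ for all $sp<1$. Finite perimeter is impossible, and dimension one is impossible without rotations. In contrast, any two polytopes of equal volume, such as a cube and a regular tetrahedron, can be cut into the same finitely many pieces with boundaries of finite area.
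\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with the regularity of the pieces in two classical dissection problems. We call an orientation-preserving isometry of $\R^k$ a \emph{motion}. Two sets $A,B\subset\R^k$ are \emph{equidecomposable} if there are a partition of $A$ into finitely many pieces $A_1,\dots,A_P$ and motions $\gamma_1,\dots,\gamma_P$ such that the sets $\gamma_iA_i$ partition $B$. The two problems are the following:
\begin{itemize}
\item[(i)] \emph{Tarski's circle squaring problem} \cite{Ta}. Is a disk equidecomposable with a square of the same area? The answer is negative for pieces bounded by Jordan curves, even if the curves themselves are ignored \cite{DHK}. It is positive for arbitrary pieces \cite{L90} and for Borel pieces \cite{MU}.
\item[(ii)] \emph{Hilbert's third problem.} Can two polyhedra of equal volume always be cut into the same pieces, if boundaries are ignored? For polyhedral pieces, a cube and a regular tetrahedron form a counterexample \cite{De}. For arbitrary or Borel pieces the answer is again positive \cite{L92,MU}.
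\end{itemize}
Both problems are thus rigid for regular pieces and flexible for rough ones. To locate the transition, we measure the regularity of a bounded set $X$ by the volume $|(\p X)_r|$ of the open $r$-neighborhood of its topological boundary. The \emph{upper Minkowski dimension} of $\p X$ is the infimum of all $\Delta$ with $|(\p X)_r|=O(r^{k-\Delta})$ as $r\to0$. M\'ath\'e, Noel and Pikhurko \cite{MNP} squared the circle with pieces whose boundaries have dimension at most $1.987$. This leaves two questions:
\begin{itemize}
\item[(Q1)] What is the least possible dimension of the boundaries in a circle squaring, and is it attained?
\item[(Q2)] Can the pieces, in either of the two problems, have finite perimeter?
\end{itemize}

\subsection{Main results}

We answer both questions. The first theorem shows that the pieces need not be rougher than the two given sets, up to a logarithm.

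\begin{thm}
\label{thm:main}
Let $k\geq2$ and $\Delta\in[k-1,k)$. Let $A,B\subset\R^k$ be bounded Borel sets with $|A|=|B|>0$ and $|(\p A)_r|+|(\p B)_r|=O(r^{k-\Delta})$. Then $A$ and $B$ are equidecomposable with Borel pieces $A_1,\dots,A_P$ which satisfy
\[
|(\p A_i)_r|\leq C\,r^{k-\Delta}|\log r|^4\quad\text{for all }r\in(0,\tfrac12].
\]
In particular, the circle can be squared with Borel pieces whose boundaries have upper Minkowski dimension at most one, and for which $\chi_{A_i}\in W^{s,p}(\R^2)$ whenever $s\in(0,1)$, $p\in[1,\infty)$ and $sp<1$.
\end{thm}

For polytopes, by which we mean finite unions of compact $k$-dimensional simplices, the logarithm can be removed. As in Hilbert's problem, the boundaries of the pieces are not reassembled here.

\begin{thm}
\label{thm:Hilbert}
Let $k\geq3$ and let $A,B\subset\R^k$ be polytopes of equal volume. Then there are disjoint open sets $A_1,\dots,A_P$ and motions $\gamma_1,\dots,\gamma_P$ such that the sets $\gamma_iA_i$ are disjoint,
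\[
A=\bigcup_{i=1}^P\overline{A_i},\qquad B=\bigcup_{i=1}^P\gamma_i\overline{A_i},\qquad\text{and}\qquad |(\p A_i)_r|\leq Cr\ \text{ for all }r\in(0,\tfrac12].
\]
In particular, $\mathcal H^{k-1}(\p A_i)<\infty$ and $\chi_{A_i}\in BV(\R^k)$.
\end{thm}

For the disk, neither the loss in Theorem \ref{thm:main} nor the use of rotations can be avoided.

\begin{thm}
\label{thm:rigid}
Let $A\subset\R^2$ be a disk and $B$ a square. Suppose that $A_1,\dots,A_P$ are measurable sets and $\gamma_1,\dots,\gamma_P$ are isometries with $\chi_A=\sum_i\chi_{A_i}$ and $\chi_B=\sum_i\chi_{\gamma_iA_i}$ almost everywhere.
\begin{itemize}
\item[(i)] At least one of the sets $A_i$ has infinite perimeter.
\item[(ii)] If all $\gamma_i$ are translations, then at least one of the sets $\p A_i$ has upper Minkowski dimension at least $1+\frac1{9P(P+2)}$.
\end{itemize}
\end{thm}

Some comments are in order. As $\p A\subset\bigcup_i\p A_i$, the dimension in Theorem \ref{thm:main} cannot be lowered below that of $\p A$. The answer to (Q1) is therefore one, and this value is attained, but never by translations alone. The answer to (Q2) is negative for Tarski's problem and positive for Hilbert's. The reason is that the obstruction to squaring the circle lives on a set of codimension one, whereas Dehn's invariant lives on the edges.

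We do not claim that the fourth power of the logarithm is optimal, and we do not estimate the number of pieces. The proofs use neither discrepancy estimates nor an infinite matching theorem.

\subsection{Literature and context}

Laczkovich \cite{L90,L92} proved that bounded sets in $\R^k$ of equal positive measure are equidecomposable by translations if their boundaries have upper Minkowski dimension less than $k$. Grabowski, M\'ath\'e and Pikhurko \cite{GMP} obtained Lebesgue and Baire measurable pieces. Marks and Unger \cite{MU} obtained Borel pieces, and introduced the reduction to bounded integer-valued flows which we also use. Unger, Varadarajan and Weilacher \cite{UVW} squared the circle with pieces that are both $F_\sigma$ and $G_\delta$.

The work closest to ours is \cite{MNP}. There the boundaries of the pieces have dimension at most $k-\zeta$ for some $\zeta>0$, and for circle squaring any $\zeta<\frac1{73}$ is admissible. All of these constructions use translations only. By Theorem \ref{thm:rigid} (ii), no choice of their parameters can lead to dimension one.

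On the rigid side, the classical results are those of Dehn \cite{De}, of Dubins, Hirsch and Karush \cite{DHK}, and of Gardner \cite{Ga}, who excluded circle squaring by locally discrete groups. Theorem \ref{thm:rigid} (i) is a measure-theoretic form of the idea of \cite{DHK} that convex and concave arcs have to balance.

A similar dichotomy occurs for differential inclusions in elasticity, which are often rigid in $BV$ and flexible in $L^\infty$. R\"uland, Zillinger and Zwicknagl \cite{RZZ} showed for a model problem that flexibility persists in $W^{s,p}$ for small $sp$. Their scheme resolves a finite collection of cells in each step. Regularity then follows by weighing the decay of the unresolved volume against the growth of the perimeter which has been created. We take this strategy from \cite{RZZ}.

\subsection{Main ideas}

The role of the differential inclusion is played by the equation
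\begin{equation}
\label{eq:div}
\chi_A-\chi_B=\sum_{s\in S}\big(g_s-g_s\circ s^{-1}\big),
\end{equation}
where $S$ is a finite set of motions and the unknowns $g_s$ are bounded and integer-valued. In stage $m$ we cut the unresolved part of $\chi_A-\chi_B$ at scale $2^{-m}$, and cancel congruent cells of opposite sign. This uses infinitely many motions, which have to be expressed through $S$. Each intermediate position of a cell adds a copy of its boundary. An exponential growth of the number of copies, like the growth of the $BV$ norm in \cite{RZZ}, would cost a positive amount of dimension. We reduce the number of copies in stage $m$ to $O(m^3)$, by three means:
\begin{itemize}
\item[(i)] \emph{Sorting.} The unresolved cells are packed into a cube of exponentially small diameter. By a theorem of Bene\v s \cite{Be}, they can then be permuted arbitrarily in $O(m)$ moves, each of which translates a subfamily of the cells by one common vector.
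\item[(ii)] \emph{Small translations from rotations.} If $R$ is the planar rotation with $R+R^{-1}=\frac12\Id$, the translation by $2^{-m}v$ is a word of length $O(m)$ in $R$ and the translation by $v$. This is the familiar exponential distortion of translations in solvable groups.
\item[(iii)] \emph{Disjoint lanes.} The intermediate positions of all stages must have bounded overlap, and they must accumulate only on a small set. We perform the $n$-th instruction at distance about $n^{-2}$ from the origin, and execute it along lines which are reserved for it. The positions then accumulate only on a set of dimension at most $\frac1{12}$.
\end{itemize}
For the disk, the cells of stage $m$ have total perimeter $O(1)$, and summation gives the factor $|\log r|^4$. For polytopes, the unresolved cells can be confined to a number $O(2^{(k-2)m})$, and their perimeters are summable.

\subsection{Organization of the article}

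Section \ref{sec:pre} reduces equidecomposition to \eqref{eq:div} and collects some arithmetic. In Section \ref{sec:alg} we introduce cascades, state our main tool (Proposition \ref{prop:real}) and describe the algorithm behind it. The lanes are built in Section \ref{sec:transport}. Section \ref{sec:quant} contains the estimates and the proof of Proposition \ref{prop:real}. Theorems \ref{thm:main} and \ref{thm:Hilbert} are deduced in Section \ref{sec:general}. The Appendix, Section \ref{sec:append}, proves Theorem \ref{thm:rigid} and can be read independently.

\section{Preliminaries}
\label{sec:pre}

Here we fix notation and prove the auxiliary results. Throughout, $k\geq2$, $\Ball(x,r)$ is an open ball and $\tau_v$ is the translation by $v$. The constants $C,c>0$ may depend on the data of the problem, but not on the scale $r$, the stage $m$ or the time $n$.

\subsection{Boundary neighborhoods and Sobolev regularity}

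A \emph{packet} is a bounded Borel function $f:\R^k\to\Z$ whose \emph{support} $\{f\neq0\}$ is bounded. For an isometry $\gamma$ we write $\gamma f:=f\circ\gamma^{-1}$. We set
\[
V_r(f):=\{x\in\R^k: f\text{ is not constant on }\Ball(x,r)\},\qquad\omega_r(f):=|V_r(f)|.
\]
The set $V_r(f)$ is open, $V_r(\chi_X)=(\p X)_r$ and $\omega_r(\gamma f)=\omega_r(f)$. For every pointwise finite sum we have
\begin{equation}
\label{eq:subadd}
V_r\Big(\sum_if_i\Big)\subset\bigcup_iV_r(f_i).
\end{equation}

\begin{defi}
A \emph{gauge} is a function $\phi:(0,\frac12]\to(0,\infty)$ with $\phi(r)\geq cr$ and $\phi(r)\to0$ as $r\to0$. A packet $f$ is \emph{$\phi$-regular} if $\omega_r(f)\leq C\phi(r)$ for all $r\in(0,\frac12]$. A set is $\phi$-regular if its characteristic function is. A packet is \emph{$\phi$-trivial} if it equals, at every point, a finite sum of terms $g-sg$, with $\phi$-regular packets $g$ and motions $s$.
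\end{defi}

The $\phi$-trivial packets form a group. The $\phi$-regular sets are Jordan measurable and include all cubes and polytopes. Their class is preserved by motions, finite unions, intersections and differences. The level sets $\{f\geq i\}$, $i\geq1$, of a $\phi$-regular packet are $\phi$-regular.

\begin{rmk}
\label{rmk:Sob}
For small $y$ we have $\|\tau_y\chi_X-\chi_X\|_{L^p}^p\leq|(\p X)_{2|y|}|$. Hence the bound $|(\p X)_r|\leq Cr|\log r|^4$ implies $\chi_X\in W^{s,p}$ for $sp<1$, and the bound $|(\p X)_r|\leq Cr$ implies $\chi_X\in BV$. In the second case, an $r$-separated subset of $\p X$ has at most $Cr^{1-k}$ points, so that $\mathcal H^{k-1}(\p X)<\infty$.
\end{rmk}

\subsection{From flows to equidecompositions}

We write $X\approx Y$ if $X$ and $Y$ are equidecomposable with $\phi$-regular pieces. This is an equivalence relation on $\phi$-regular sets. By $X\sqcup Y$ we denote the union of disjoint translates of $X$ and $Y$, which is well-defined up to $\approx$. The second step of the following proof is Zylev's cancellation argument \cite{Zy}.

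\begin{lem}
\label{lem:flow}
Let $X,Y$ be $\phi$-regular sets with $|X|>0$. If $\chi_X-\chi_Y$ is $\phi$-trivial, then $X\approx Y$.
\end{lem}

\begin{proof}
\emph{Step 1: Adding a common set.} Since $-(g-sg)=sg-s^{-1}(sg)$, a decomposition into level sets gives finitely many $\phi$-regular sets $E_i$ and motions $s_i$ with
\[
\chi_X+\sum_i\chi_{s_iE_i}=\chi_Y+\sum_i\chi_{E_i}.
\]
Consider the atoms of the finite ring generated by all these sets. Each atom is contained in equally many sets on the two sides. Hence $X\sqcup E\approx Y\sqcup E$, where $E:=\bigsqcup_iE_i$.

\emph{Step 2: Cancellation.} Suppose first that $2|E|<|X|$. Let $\Phi:X\sqcup E\to Y\sqcup E$ be the bijection given by the equidecomposition, and put
\[
X_0:=X\cap\Phi^{-1}(Y),\qquad X':=X\setminus X_0,\qquad Y':=Y\setminus\Phi(X_0).
\]
Then $X'\sqcup E\approx Y'\sqcup E$ and $|X_0|\geq|X|-|E|>|E|$. By Jordan measurability, fewer cubes of a fine grid meet $E$ than are contained in $X_0$. Thus $X_0\approx E\sqcup E'$ for some $E'$, and
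\[
X\approx X'\sqcup E\sqcup E'\approx Y'\sqcup E\sqcup E'\approx Y'\sqcup X_0\approx Y.
\]
In general, we use a grid to cut $E$ into finitely many parts of measure less than $|X|/2$, and cancel them one after the other.
\end{proof}

\subsection{Powers of a number and of a rotation}

Let $\lambda\in(\frac13,\frac12)$ be the positive solution of
\begin{equation}
\label{eq:lambda}
\lambda^{25}+2\lambda=1.
\end{equation}
For $n\geq1$ let $q(n)\geq0$ be the least integer with $\lambda^{q(n)}\leq n^{-4}$, so that $\lambda^{q(n)}>\lambda n^{-4}$. We define
\[
\mathcal D_n:=\Big\{\sum_{j\geq0}x_j\lambda^j:\ x_j\in\{0,\pm1,\pm2\},\ x_j=0\text{ unless }\lambda^{30}n^{-4}\leq\lambda^j\leq n^{-2}\Big\}.
\]

\begin{lem}
\label{lem:lambda}
\begin{itemize}
\item[(i)] For each integer $q\geq0$ there are integers $d_i\geq0$ with $1=\sum_{i=0}^{24}d_i\lambda^{q+i}$.
\item[(ii)] If $y=\sum_{i=0}^{24}y_i\lambda^i\neq0$ with integers $|y_i|\leq H$, then $|y|\geq cH^{-24}$, with $c$ independent of $H$.
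\item[(iii)] There are numbers $t_n\in\mathcal D_n$ with $|t_n-n^{-2}|\leq n^{-4}$ and $t_{n+1}-t_n\in\mathcal D_n$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), start from $1=\lambda^0$ and replace $\lambda^j$ by $2\lambda^{j+1}+\lambda^{j+25}$ as long as $j<q$.

For (ii), note that $y$ is a nonzero algebraic integer in a field of degree at most $25$. Its images under the embeddings of this field have modulus at most $CH$, and their product is a nonzero integer.

For (iii), let $t_n$ be the greedy expansion of $n^{-2}$ in the powers $\lambda^0,\dots,\lambda^{q(n)}$. The error is less than $\lambda^{q(n)}$. Since $\lambda^{-1}<3$, the digits lie in $\{0,1,2\}$, and they vanish unless $\lambda n^{-4}<\lambda^j\leq n^{-2}$. As $(n+1)^{-4}\geq\lambda^4n^{-4}$, both memberships follow.
\end{proof}

For $v\in\R^k\setminus\{0\}$ we fix a two-dimensional subspace containing $v$. We let $R_v\in SO(k)$ rotate this subspace by the angle $\theta:=\arccos\frac14$ and fix its orthogonal complement.

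\begin{lem}
\label{lem:Horner}
Let $y$ be a multiple of $v$, let $j\geq1$ and let $x\in2^{-j}\Z$ with $|x|\leq1$. Then $\tau_{xy}$ is a product of at most $9j$ factors from $\{R_v,R_v^{-1},\tau_y,\tau_{-y}\}$.
\end{lem}

\begin{proof}
Write $R=R_v$ and $c_h:=2\cos(h\theta)$, so that $(R^h+R^{-h})y=c_hy$. The numbers $b_h:=2^hc_h$ satisfy $b_0=2$, $b_1=1$ and $b_{h+1}=b_h-4b_{h-1}$. Hence $b_h$ is an odd integer for $h\geq1$. We can therefore choose $x_j,x_{j-1},\dots,x_1\in\{0,1\}$ successively such that
\[
x-x_jc_j-\dots-x_hc_h\in2^{1-h}\Z\quad\text{for }h=j,\dots,1.
\]
The final remainder is an integer $x_0$ with $|x_0|\leq2j+1$. Thus $xy=\sum_{h=-j}^jx_{|h|}R^hy$. With $T_h:=\tau_{x_{|h|}y}$ we obtain
\[
\tau_{xy}=\prod_{h=-j}^jR^hT_hR^{-h}=R^{-j}\,T_{-j}\,R\,T_{-j+1}\,R\cdots R\,T_j\,R^{-j}.
\]
This word contains $4j$ factors $R^{\pm1}$ and at most $4j+1$ factors $\tau_{\pm y}$.
\end{proof}

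\section{The Cascade Algorithm}
\label{sec:alg}

Both existence theorems will follow from one statement about infinite cutting procedures, which we formulate in Section \ref{sec:cascade}. In Section \ref{sec:sort} we break each stage of such a procedure into few moves. In Section \ref{sec:instr} we break the moves into elementary instructions.

\subsection{Cascades}
\label{sec:cascade}

In stage $m$ of a cascade there is a finite family of items of size $2^{-m}$. Each item is cut into parts, the parts are moved, and some of them are superposed. The results either vanish or form the items of the next stage.

\begin{defi}
\label{defi:cascade}
Let $\Delta\in[0,k)$. Fix finitely many motions $\sigma_\ell(x)=O_\ell x+v_\ell$, $\ell=1,\dots,L$, and put $\sigma_\ell^m(x):=O_\ell x+2^{-m}v_\ell$. A \emph{cascade of dimension $\Delta$} consists of the following objects for each $m\geq0$: finite sets $I_m$ and $J_m\supset I_{m+1}$, injective maps $\pi_\ell^m:I_m\to J_m$, and packets $F_a^m$ (\emph{items}) and $F_{a,\ell}^m$ (\emph{parts of class $\ell$}) for $a\in I_m$. We require:
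\begin{itemize}
\item[(C1)] $\#I_m+\#J_m\leq C2^{\Delta m}$. All items and parts of stage $m$ are bounded by $C$ and supported in $\Ball(0,C2^{-m})$.
\item[(C2)] $F_a^m=\sum_\ell F_{a,\ell}^m$ for $a\in I_m$.
\item[(C3)] For $b\in J_m$, the sum of $\sigma_\ell^mF_{a,\ell}^m$ over all $(a,\ell)$ with $\pi_\ell^m(a)=b$ equals $F_b^{m+1}$ if $b\in I_{m+1}$, and vanishes otherwise.
\end{itemize}
If (C2) is only required almost everywhere, we speak of an \emph{a.e.\ cascade}. In both cases we put
\[
\mu_m(r):=\sum_{a\in I_m}\sum_{\ell=1}^L\omega_r(F_{a,\ell}^m),\qquad\rho_m:=2^{-m(1-\Delta/k)}.
\]
\end{defi}

\begin{prop}[Realization of cascades]
\label{prop:real}
Let a cascade of dimension $\Delta$ be given, and let $\phi$ be a gauge with
\begin{equation}
\label{eq:gauge}
r^{k-\Delta}|\log r|^3+\sum_{m:\,2^{-m}\geq r}(m+1)^3\mu_m(r)\leq C\phi(r)\quad\text{for all }r\in(0,\tfrac12].
\end{equation}
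Then $\sum_{a\in I_0}F_a^0$ is $\phi$-trivial. For an a.e.\ cascade, this sum agrees almost everywhere with a $\phi$-trivial packet.
\end{prop}

The proof occupies the rest of this section and Sections \ref{sec:transport} and \ref{sec:quant}. We fix the cascade from now on.

\subsection{The sorting construction}
\label{sec:sort}

We first store the items side by side. Let $\nu_m:=\lceil\Delta m/k\rceil+\nu$ with a constant integer $\nu$, and define the sets of \emph{slots}
\[
\Sigma_m:=2^{-m}\{0,\dots,2^{\nu_m}-1\}^k,\qquad\Sigma_m':=2^{-m-1}\{0,\dots,2^{\nu_m+1}-1\}^k.
\]
Then $\Sigma_m\cup\Sigma_{m+1}\subset\Sigma_m'\subset\Ball(0,C\rho_m)$. By (C1), if $\nu$ is large there are injections $p_m:J_{m-1}\to\Sigma_m$ for all $m\geq1$. We set
\[
f_m:=\sum_{a\in I_m}\tau_{p_m(a)}F_a^m.
\]
Slots are rearranged by means of the following classical fact, whose short proof we recall.

\begin{lem}[Bene\v s \cite{Be}]
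\label{lem:Benes}
Every permutation $\pi$ of $\{0,1\}^N$ is a product of $2N-1$ permutations which change at most the coordinates $1,2,\dots,N,\dots,2,1$, respectively.
\end{lem}

\begin{proof}
Let $x'$ denote $x$ without its first coordinate. Take two copies of $\{0,1\}^{N-1}$ and join $x'$ to $\pi(x)'$ for every $x$. This bipartite multigraph is $2$-regular, so it is the union of two perfect matchings. Let $\kappa(x)\in\{0,1\}$ be the matching which contains the edge of $x$. Then $\pi$ factors into the three permutations
\[
x\mapsto(\kappa(x),x')\mapsto(\kappa(x),\pi(x)')\mapsto\pi(x).
\]
The outer ones change only the first coordinate. The middle one preserves it, and we apply induction to its two halves simultaneously.
\end{proof}

A \emph{move} replaces a packet $f$ by $f-\psi+\gamma\psi$, where $\psi$ is a packet and $\gamma$ is a motion.

\begin{lem}[Sorting]
\label{lem:sort}
There are finite sets $\mathcal V\subset\R^k\setminus\{0\}$ and $\mathcal O\subset SO(k)$ such that, for all large $m$, at most $Cm$ moves transform $f_m$ into $f_{m+1}$. They have the following properties:
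\begin{itemize}
\item[(i)] Either $\gamma\in\mathcal O$, or $\gamma=\tau_{2^{-j}v}$ with $v\in\mathcal V$, $1\leq j\leq m+1$ and $2^{-j}\leq C\rho_m$.
\item[(ii)] The packets $\psi$ and $f-\psi$ of each move, and also $f_{m+1}$, are bounded by $C$, are supported in $\Ball(0,C\rho_m)$, and satisfy $\omega_r\leq\mu_m(r)$.
\end{itemize}
For an a.e.\ cascade, the first move starts from a packet which agrees with $f_m$ almost everywhere.
\end{lem}

\begin{proof}
Let $\mathcal O$ consist of the $O_\ell$. Let $\mathcal V$ consist of the nonzero vectors among $\pm e_i$, $e_i-O_\ell e_i$ and $v_\ell$. We start from $\sum_{a,\ell}\tau_{p_m(a)}F_{a,\ell}^m$, which is $f_m$ by (C2), and treat the classes $\ell$ one after the other. We call the current image of the point $p_m(a)$ the \emph{anchor} of the part $F^m_{a,\ell}$.

\emph{Step 1: Rotation.} We apply $O_\ell$ to the whole class. An anchor $p$ is carried to $O_\ell p$.

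\emph{Step 2: Return to the slots.} Write $p=\sum_{j,i}p_{j,i}2^{-j}e_i$ in binary. For each pair $(j,i)$, in order of increasing $j$, we translate all parts with $p_{j,i}=1$ by $2^{-j}(e_i-O_\ell e_i)$. Afterwards each anchor is again at $p$.

While the digits of weight $2^{-j}$ are being treated, the anchor is at $p'+\zeta+O_\ell p''$. Here $p'\in2^{1-j}\Z^k$ collects the digits of larger weight and $p''\in2^{-m}\Z^k\cap[0,2^{-j})^k$ those of smaller weight. The vector $\zeta$ is determined by the $k$ digits of weight $2^{-j}$, and $|\zeta|\leq C2^{-j}$. If the anchor lies in a given ball of radius $C2^{-m}$, there are boundedly many possibilities for $p'$ and for these $k$ digits, and then boundedly many for $p''$. So such a ball contains boundedly many anchors.

\emph{Step 3: Translation.} We translate the whole class by $2^{-m}v_\ell$. Its parts are now $\tau_{p_m(a)}\sigma_\ell^mF_{a,\ell}^m$, and we again regard $p_m(a)$ as their anchors.

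\emph{Step 4: Permutation.} The map $p_m(a)\mapsto p_{m+1}(\pi_\ell^m(a))$ extends to a permutation of $\Sigma_m'$. Binary digits identify $\Sigma_m'$ with $\{0,1\}^{k(\nu_m+1)}$, and we apply Lemma \ref{lem:Benes}. A factor which changes the digit $(j,i)$ is performed by two moves, with the translations by $2^{-j}e_i$ and by $-2^{-j}e_i$. At any time a slot carries at most two parts of the class.

Once all classes have been treated, the total is $f_{m+1}$ by (C3). We have used at most $Cm$ moves, and they satisfy (i). Every packet in (ii) is a sum of moved copies of distinct parts of stage $m$. These copies are supported within distance $C2^{-m}$ of their anchors, so they have bounded overlap and lie in $\Ball(0,C\rho_m)$. Together with \eqref{eq:subadd} this gives (ii).
\end{proof}

\subsection{The algorithm and its well-definedness}
\label{sec:instr}

The translations in Lemma \ref{lem:sort} are exponentially small in $m$. We now express them through rotations and through translations which are only polynomially small.

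\begin{alg}
\label{alg:main}
We define a \emph{passive} packet $\alpha_n$, an \emph{active} packet $\beta_n$ and a motion $\iota_n$, the \emph{instruction}, for all large times $n$.
\begin{itemize}
\item[Step 0:] Data. Fix a finite set $\mathcal R\subset SO(k)\setminus\{\pm\Id\}$ which contains $R_v^{\pm1}$ for all $v\in\mathcal V$, and such that each element of $\mathcal O$ is a product of at most two elements of $\mathcal R$. For a large integer $K$ put $n_m:=1+K\sum_{i=1}^{m-1}i^2$. The $Km^2$ times $n\in[n_m,n_{m+1})$ form \emph{stage $m$}.
\item[Step 1:] Initialization. Fix a large $m_1$, and begin with $f_{m_1}$ at time $n_{m_1}$.
\item[Step 2:] Update. In stage $m\geq m_1$, go through the moves $f\mapsto f-\psi+\gamma\psi$ of Lemma \ref{lem:sort}, and factor each $\gamma$ as follows.
\begin{itemize}
\item[(a)] If $\gamma\in\mathcal O$, write it as a product of at most two elements of $\mathcal R$.
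\item[(b)] If $\gamma=\tau_{2^{-j}v}$, apply Lemma \ref{lem:lambda} (i) with $q:=q(n_m)$ to write
\[
2^{-j}v=\sum_{i=0}^{24}(d_i2^{-j})\,\lambda^{q+i}v.
\]
Factor the $i$-th of these translations by Lemma \ref{lem:Horner}, with $x=d_i2^{-j}$ and $y=\lambda^{q+i}v$.
\end{itemize}
Each factor occupies one time $n$. We let $\iota_n$ be this factor, $\alpha_n:=f-\psi$, and $\beta_n$ the image of $\psi$ under the factors of $\gamma$ which have already been applied. After the last move, fill the remaining times of the stage with $\alpha_n:=f_{m+1}$, $\beta_n:=0$ and $\iota_n:=\Id$.
\end{itemize}
\end{alg}

\begin{prop}
\label{prop:well}
If first $K$ and then $m_1$ are chosen large enough, Algorithm \ref{alg:main} is well-defined. For each time $n$ in a stage $m\geq m_1$ we have $cm^3\leq n\leq Cm^3$, and the following holds:
\begin{itemize}
\item[(i)] $\alpha_{n+1}+\beta_{n+1}=\alpha_n+\iota_n\beta_n$, and $\alpha_n+\beta_n=f_{m_1}$ at the first time. For an a.e.\ cascade, these identities hold almost everywhere.
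\item[(ii)] $\iota_n\in\mathcal R\cup\{\Id\}$, or $\iota_n=\tau_{xv}$ with $x\in\mathcal D_n$ and $v\in\mathcal V$.
\item[(iii)] The packets $\alpha_n$, $\beta_n$ and $\iota_n\beta_n$ are bounded by $C$ and satisfy $\omega_r\leq\mu_m(r)$. The support of each has diameter at most $C\rho_m$ and lies in $\Ball(0,Cn^{-3})$.
\end{itemize}
\end{prop}

\begin{proof}
A stage has at most $Cm$ moves, each with at most $225(m+1)$ factors. So $Km^2$ times suffice if $K$ is large. For large $m$ we have $m\leq n_m\leq n_{m+1}\leq2n_m$. Since $\rho_m$ decays exponentially, while $n_m\leq Cm^3$, we also have
\[
d_i2^{-j}\leq C\lambda^{-q-24}\rho_m\leq Cn_m^4\rho_m\leq1
\]
for large $m$. Thus Lemma \ref{lem:Horner} is applicable.

Property (i) holds by construction. Property (ii) follows from
\[
\lambda^{25}n^{-4}\leq\lambda^{q+i}\leq n_m^{-4}\leq16n^{-4}\leq n^{-2}.
\]
For (iii) we use Lemma \ref{lem:sort} (ii). The rotations preserve the distance to the origin, and each of the at most $Cm$ translations within one move changes it by at most $Cn^{-4}$. Hence the supports stay within distance $C\rho_m+Cmn^{-4}\leq Cn^{-3}$ of the origin.
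\end{proof}

\section{Transport Constructions}
\label{sec:transport}

The instructions still range over an infinite set of motions, and all the packets $\alpha_n,\beta_n$ lie near the origin. In this section we move the packets of time $n$ to an address $z_n$ of their own, and execute the instructions there with a fixed finite set of motions.

Choose a unit vector $e$ which is not parallel to any $v\in\mathcal V$ and is not an eigenvector of any $R\in\mathcal R$. This is possible since $k\geq2$ and $\pm\Id\notin\mathcal R$, so that only finitely many proper subspaces are excluded. With the numbers from Lemma \ref{lem:lambda} (iii) we put
\[
z_n:=t_ne.
\]

\begin{prop}[Transport]
\label{prop:transport}
If $m_1$ is large enough, there are a finite set $S$ of motions, a bounded set $Y\subset\R^k$, and for each time $n$ a list $\mathcal T_n$ of at most $Cn^{1/3}$ pairs $(g,s)$, such that
\begin{equation}
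\label{eq:tick}
\tau_{z_n}(\alpha_n+\beta_n)-\tau_{z_{n+1}}(\alpha_n+\iota_n\beta_n)=\sum_{(g,s)\in\mathcal T_n}(g-sg).
\end{equation}
Here $s\in S$, and $g$ is the image of $\alpha_n$ or $\beta_n$ under a motion. Moreover:
\begin{itemize}
\item[(i)] Each $g$ in $\mathcal T_n$ is supported in $(Y)_{Cn^{-2}}$, and $|(Y)_r|\leq Cr^{k-1/12}$ for $r\leq1$.
\item[(ii)] Each point of $\R^k$ lies in the support of at most $C$ of the packets $g$ from all the lists together.
\end{itemize}
\end{prop}

We begin with a one-dimensional building block, and then place copies of it on separate lines.

\subsection{A basic building block}

A \emph{path} from $0$ to $x$ is a sequence $0=y_0,y_1,\dots,y_M=x$ of real numbers, its \emph{vertices}, whose steps $y_{i+1}-y_i$ lie in $\{\pm\lambda^0,\dots,\pm\lambda^{24}\}$.

\begin{lem}
\label{lem:path}
There is a bounded set $Z\ni0$ in $\R$ which, for each $r\in(0,1]$, can be covered by $Cr^{-1/12}$ intervals of length $r$, and which has the following property. For all $n\geq1$ and $x\in\mathcal D_n$ there is a path from $0$ to $x$ with
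\[
M\leq Cn^{1/3},\qquad\dist(y_i,Z)\leq Cn^{-2},\qquad|y_i-y_{i'}|\geq cn^{-8}\ \text{ for }i\neq i'.
\]
\end{lem}

\begin{proof}
\emph{Step 1: Paths to the powers of $\lambda$.} For $j\leq24$ let $\Gamma_j$ be the single step from $0$ to $\lambda^j$. For $j\geq25$, equation \eqref{eq:lambda} gives $\lambda^j=\lambda^{j-25}-2\lambda^{j-24}$. We let $\Gamma_j$ consist of the steps of $\Gamma_{j-25}$, followed twice by the negatives of the steps of $\Gamma_{j-24}$. By induction, $\Gamma_j$ has at most $3^{j/24}\leq2^{j/12}$ steps. Let $Z_j$ consist of the vertices of $\Gamma_j$ and their negatives, and let $Z:=\bigcup_jZ_j$.

\emph{Step 2: Covering $Z$.} For $j\geq25$, each point of $Z_j$ lies within distance $\lambda^{j-25}$ of $Z_{j-25}\cup Z_{j-24}$. Fix $h\geq24$ and iterate this until the index is at most $h$. It follows that each point of $Z$ lies within distance $\sum_{j>h}\lambda^{j-25}\leq C\lambda^h$ of $\bigcup_{j\leq h}Z_j$. The latter set has at most $C2^{h/12}\leq C\lambda^{-h/12}$ elements. This proves that $Z$ is bounded, and it proves the covering property.

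\emph{Step 3: General endpoints.} For $x=\sum_jx_j\lambda^j\in\mathcal D_n$ we concatenate $|x_j|$ copies of $\pm\Gamma_j$ for each $j$. All indices which occur satisfy $2^j\leq\lambda^{-j}\leq Cn^4$, so there are at most $Cn^{1/3}$ steps. Each vertex is the sum of an element of $Z$ and of a number of modulus at most $2\sum_{\lambda^j\leq n^{-2}}\lambda^j\leq4n^{-2}$.

Finally we erase loops until all vertices are distinct. The difference of two vertices is then a nonzero integer combination of $\lambda^0,\dots,\lambda^{24}$ with coefficients bounded by $Cn^{1/3}$. Lemma \ref{lem:lambda} (ii) yields the separation.
\end{proof}

\subsection{Lanes}

Fix $w_0\neq0$ orthogonal to $e$, and define the finite set of directions
\[
\mathcal W:=\mathcal V\cup\{e-Re:R\in\mathcal R\}\cup\{w_0,e-w_0\}.
\]
By the choice of $e$, no element of $\mathcal W$ is a multiple of $e$. Given a constant $C_0$, the \emph{lane} $\mathcal L(n,w)$ is the $C_0n^{-3}$-neighborhood of the line $z_n+\R w$.

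\begin{lem}
\label{lem:lanes}
Each point of $\R^k$ lies in at most $C$ of the lanes $\mathcal L(n,w)$, $n\geq1$, $w\in\mathcal W$.
\end{lem}

\begin{proof}
Fix $w$ and a linear functional $\Lambda$ with $\Lambda(w)=0$ and $\Lambda(e)=1$. If $x\in\mathcal L(n,w)$, then $|\Lambda(x)-n^{-2}|\leq Cn^{-3}$. Except for boundedly many $n$, this implies $\Lambda(x)>0$ and $|\Lambda(x)^{-1/2}-n|\leq C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transport}}

We set
\[
S:=\mathcal R\cup\{\tau_{\pm\lambda^iw}:0\leq i\leq24,\ w\in\mathcal W\},\qquad Y:=\{yw:y\in Z,\ w\in\mathcal W\}.
\]
The bound for $|(Y)_r|$ follows from Lemma \ref{lem:path}.

\emph{Step 1: Slides.} Let $g_0$ be a moved copy of $\alpha_n$ or $\beta_n$ which is supported in $\mathcal L(n,w)\cap\Ball(0,Cn^{-2})$, and let $x\in\mathcal D_n$. With the path from Lemma \ref{lem:path} we have
\begin{equation}
\label{eq:slide}
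g_0-\tau_{xw}g_0=\sum_{i=0}^{M-1}(g_i-s_ig_i),\qquad g_i:=\tau_{y_iw}g_0,\quad s_i:=\tau_{(y_{i+1}-y_i)w}\in S.
\end{equation}
We call this a \emph{slide} in direction $w$. All $g_i$ are supported in $\mathcal L(n,w)\cap(Y)_{Cn^{-2}}$. Their supports have diameter at most $C\rho_m$, and they are translates of each other by vectors of length at least $cn^{-8}\geq cm^{-24}$. If $m_1$ is large, they are therefore pairwise disjoint.

\emph{Step 2: Executing the instruction.} We expand $\tau_{z_n}\beta_n-\tau_{z_n}\iota_n\beta_n$. If $\iota_n=\tau_{xv}$, this is a slide of $\tau_{z_n}\beta_n$ in direction $v$. If $\iota_n=R\in\mathcal R$, put $g:=\tau_{z_n}\beta_n$, $g_0:=Rg=\tau_{Rz_n}R\beta_n$ and $w:=e-Re$. Then
\[
\tau_{z_n}\beta_n-\tau_{z_n}R\beta_n=(g-Rg)+(g_0-\tau_{t_nw}g_0).
\]
The first bracket contributes the pair $(g,R)$. The second one is a slide, because $t_n\in\mathcal D_n$ and $Rz_n$ lies on the line $z_n+\R w$.

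\emph{Step 3: Passing to the next address.} Let $x:=t_{n+1}-t_n\in\mathcal D_n$, so that $|x|\leq Cn^{-3}$ and
\[
z_{n+1}-z_n=xw_0+x(e-w_0).
\]
Two slides, in the directions $w_0$ and $e-w_0$, carry $\tau_{z_n}\alpha_n$ to $\tau_{z_{n+1}}\alpha_n$. Both start from packets supported in $\Ball(z_n,Cn^{-3})$. Two further slides do the same for $\iota_n\beta_n$.

By Proposition \ref{prop:well} (iii), one constant $C_0$ in the definition of the lanes serves for all these slides. Adding the identities of Steps 2 and 3 gives \eqref{eq:tick}, with at most five slides and at most one further pair $(g,R)$. In this pair, $g$ is supported in $\Ball(z_n,Cn^{-3})\subset\mathcal L(n,w_0)$. Property (i) follows from Step 1. A point lies in the support of at most six packets from $\mathcal T_n$, and only if it lies in a lane of time $n$. Hence (ii) follows from Lemma \ref{lem:lanes}. \qed

\section{Quantitative Analysis}
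\label{sec:quant}

We now sum over all times. For $s\in S$ let
\[
G_s:=\sum_{n\geq n_{m_1}}\ \sum_{g:\,(g,s)\in\mathcal T_n}g,
\]
where the entries of the lists are counted with multiplicity. We first show that these functions solve an equation of the form \eqref{eq:div}, and then estimate their regularity.

\begin{lem}[$L^\infty$ control]
\label{lem:Linf}
Each $G_s$ is a packet. With $z:=z_{n_{m_1}}$ we have
\[
\tau_zf_{m_1}=\sum_{s\in S}(G_s-sG_s)
\]
at every point, or almost everywhere in the case of an a.e.\ cascade.
\end{lem}

\begin{proof}
By Proposition \ref{prop:transport} (ii), at each point at most $C$ terms of $G_s$ are nonzero, and each term is bounded by $C$. By part (i) of that proposition the support is bounded.

By Proposition \ref{prop:well} (i), the sum of the left-hand sides of \eqref{eq:tick} over $n_{m_1}\leq n<n'$ equals
\[
\tau_zf_{m_1}-\tau_{z_{n'}}(\alpha_{n'}+\beta_{n'}).
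\]
The second term is supported in $\mathcal L(n',w_0)$. By Lemma \ref{lem:lanes}, it vanishes at any given point for all large $n'$. At the same point, the corresponding sums of the right-hand sides are eventually equal to $\sum_s(G_s-sG_s)$.
\end{proof}

\begin{lem}[Boundary control]
\label{lem:bdry}
For $s\in S$ and $r\in(0,\frac12]$ we have
\[
\omega_r(G_s)\leq C\Big(r+r^{k-\Delta}|\log r|^3+\sum_{m:\,2^{-m}\geq r}m^3\mu_m(r)\Big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:subadd} it suffices to estimate the measure of the union of the sets $V_r(g)$, over all packets $g$ in the lists. Stage $m$ has $Km^2$ times, and each of them contributes at most $Cn^{1/3}\leq Cm$ packets. So stage $m$ contributes at most $Cm^3$ packets. We distinguish three cases.
\begin{itemize}
\item[(a)] \emph{Stages with $2^{-m}\geq r$.} Here we use the perimeter bound $\omega_r(g)\leq\mu_m(r)$. The total is at most $C\sum_{2^{-m}\geq r}m^3\mu_m(r)$.
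\item[(b)] \emph{Times $n\leq r^{-1/2}$ in stages with $2^{-m}<r$.} Here we use the volume bound $\omega_r(g)\leq C(\rho_m^k+r^k)$, which holds since the support of $g$ has diameter at most $C\rho_m$. The total is at most
\[
C\sum_{2^{-m}<r}m^32^{-m(k-\Delta)}+Cr^k\sum_{n\leq r^{-1/2}}n^{1/3}\leq Cr^{k-\Delta}|\log r|^3+Cr^{k-2/3}.
\]
\item[(c)] \emph{Times $n>r^{-1/2}$.} By Proposition \ref{prop:transport} (i), all these sets $V_r(g)$ lie in $(Y)_{Cr}$, which has measure at most $Cr^{k-1/12}$.
\end{itemize}
As $k\geq2$, both $r^{k-2/3}$ and $r^{k-1/12}$ are at most $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:real}]
By \eqref{eq:gauge} and Lemma \ref{lem:bdry}, the packets $G_s$ are $\phi$-regular. So $\tau_zf_{m_1}$ is $\phi$-trivial by Lemma \ref{lem:Linf}.

Again by \eqref{eq:gauge}, each individual part $F^m_{a,\ell}$ is $\phi$-regular. Conditions (C2) and (C3) then show that $\sum_{a\in I_m}F_a^m$ and $\sum_{a\in I_{m+1}}F_a^{m+1}$ differ by a $\phi$-trivial packet. We use this for the finitely many $m<m_1$. Finally, $\sum_{a\in I_{m_1}}F_a^{m_1}$ differs from $\tau_zf_{m_1}$ by a $\phi$-trivial packet, since the latter arises by translating finitely many items.

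For an a.e.\ cascade, the same identities hold almost everywhere.
\end{proof}

\section{General Domains and Polytopes}
\label{sec:general}

It remains to produce cascades. For general sets we use dyadic cubes. For polytopes we use a self-similar decomposition, whose dimension is lower by one.

\subsection{Proof of Theorem \ref{thm:main}}

After translating $A$ and $B$ and scaling them by a common factor, we may assume that $A,B\subset[0,1)^k$. Let $\phi(r):=r^{k-\Delta}|\log r|^4$.

\emph{Step 1: The cascade.} The elements of $I_m$ will be pairs $(\pm,Q)$, where $Q=x_Q+[0,2^{-m})^k$ is a dyadic cube. The associated items are
\[
F^m_{(+,Q)}:=\tau_{-x_Q}\chi_{A\cap Q},\qquad F^m_{(-,Q)}:=-\tau_{-x_Q}\chi_{B\cap Q}.
\]
We call $(+,Q)$ \emph{full} if $Q\subset A$, and $(-,Q)$ full if $Q\subset B$. Let $I_0$ consist of the two pairs $(\pm,[0,1)^k)$, so that the sum of its items is $\chi_A-\chi_B$.

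The classes are the pairs $\ell=(\pm,y)$ with $y\in\{0,1\}^k$, and $\sigma_\ell:=\tau_{-y/2}$. If an item has the sign of $\ell$, its part of class $\ell$ is its restriction to $2^{-m-1}(y+[0,1)^k)$. Otherwise this part is zero. Thus $\sigma^m_\ell$ carries each nonzero part to the item of a \emph{child} $(\pm,Q')$, where $Q'\subset Q$ has side length $2^{-m-1}$.

Among the children of all elements of $I_m$, we form as many disjoint couples as possible which consist of two full children of opposite signs. The two members of a couple receive the same index in $J_m$. They belong to different classes, and their items add up to zero. Every other part, whether zero or not, receives an index of its own. We let $I_{m+1}$ consist of the uncoupled children with nonzero item. Then (C2) and (C3) hold, the maps $\pi^m_\ell$ are injective, and $\#J_m\leq L\#I_m$.

\emph{Step 2: Counting cubes.} If an element of $I_m$ is not full, its cube meets $\p A\cup\p B$. There are at most $C2^{\Delta m}$ such cubes. For $m\geq1$ all full elements of $I_m$ have the same sign. By (C2) and (C3),
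\[
\sum_{a\in I_m}\int F_a^m\,dx=|A|-|B|=0.
\]
Hence there are at most as many full elements as elements which are not full. This gives (C1).

\emph{Step 3: Boundary estimate.} For every cube $Q'$ we have
\[
V_r(\chi_{A\cap Q'})\subset(\p Q')_r\cup\big((\p A)_r\cap(Q')_r\big),
\]
and likewise for $B$. If $r\leq2^{-m}$, the neighborhoods $(Q')_r$ of the dyadic cubes of side length $2^{-m-1}$ have bounded overlap. Since $\Delta\geq k-1$, we infer that
\[
\mu_m(r)\leq C2^{\Delta m}2^{-m(k-1)}r+Cr^{k-\Delta}\leq Cr^{k-\Delta}\quad\text{for }r\leq2^{-m}.
\]
Thus \eqref{eq:gauge} holds. By Proposition \ref{prop:real}, $\chi_A-\chi_B$ is $\phi$-trivial, and Lemma \ref{lem:flow} gives $A\approx B$. The Sobolev regularity follows from Remark \ref{rmk:Sob}. \qed

\subsection{Proof of Theorem \ref{thm:Hilbert}}

Here $\phi(r):=r$. A packet is \emph{polyhedral} if it is an integer combination of characteristic functions of polytopes. We write $f\equiv f'$ if $f-f'$ agrees almost everywhere with a finite sum of terms $g-sg$, with polyhedral $g$ and motions $s$. The dilation $\delta f:=f(2\,\cdot)$ preserves this relation.

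We use the classical fact that any two $k$-dimensional parallelepipeds of equal volume are scissors congruent by translations \cite{Ha}. By stacking boxes with unit cross-section, it implies:
\begin{equation}
\label{eq:boxes}
\begin{gathered}
\text{an integer combination of characteristic functions of parallelepipeds}\\
\text{is $\equiv0$ if its integral vanishes.}
\end{gathered}
\end{equation}
The first two steps below are also classical, and follow Hadwiger \cite{Ha}.

\emph{Step 1: Cylinders.} For linearly independent vectors $v_1,\dots,v_N$ let
\[
\langle v_1,\dots,v_N\rangle:=\Big\{\sum_it_iv_i:1\geq t_1\geq\dots\geq t_N\geq0\Big\}.
\]
Every simplex is a translate of such a set. We split this set according to the index $i\in\{0,\dots,N\}$ with $t_i\geq\frac12\geq t_{i+1}$. This decomposes it, up to null sets, into translates of the Minkowski sums
\[
\tfrac12\langle v_1,\dots,v_i\rangle+\tfrac12\langle v_{i+1},\dots,v_N\rangle,\qquad i=0,\dots,N.
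\]
For $i=0$ and $i=N$ this is the original simplex, scaled by $\frac12$.

Given a basis of $\R^k$ and a division of it into $j$ consecutive blocks, we call the Minkowski sum of the simplices of the blocks a \emph{cylinder of order $j$}. Apply the above decomposition in each block. It shows that a cylinder $X$ of order $j$ is the nonoverlapping union of $2^j$ translates of $\frac12X$ and of finitely many translates of sets $\frac12X'$. Here each $X'$ is a cylinder over the same basis and has order larger than $j$.

For a cylinder $X$, let $Q_X$ be a cube of volume $|X|$ and put $h_X:=\chi_X-\chi_{Q_X}$.

\emph{Step 2: Cylinders of order at least $k-1$ satisfy $h_X\equiv0$.} For order $k$ this is \eqref{eq:boxes}. For order $k-1$ we have $X=T+\Pi$, where $T$ is a triangle and $\Pi$ is a $(k-2)$-dimensional parallelepiped spanning a subspace $E$. Let $T'$ be the orthogonal projection of $T$ to $E^\perp$.

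Both $T+\Pi$ and $T'+\Pi$ tile $T+E=T'+E$ under the lattice generated by the edges of $\Pi$. Intersecting the two tilings shows that $\chi_{T+\Pi}\equiv\chi_{T'+\Pi}$. Now cut $T'$ along a midline and turn the small triangle by the angle $\pi$, so that a parallelogram results. This half-turn of $E^\perp$ extends to a motion of $\R^k$ which does not change the $E$-component. So $\chi_{T'+\Pi}$ is equivalent to the characteristic function of a parallelepiped, and \eqref{eq:boxes} applies.

\emph{Step 3: The cascade.} Triangulate $A$ and $B$. Let $\mathcal X$ be the finite set of all cylinders of order at most $k-2$ over the bases which belong to the simplices of these triangulations. By \eqref{eq:boxes} and $|A|=|B|$,
\begin{equation}
\label{eq:start}
\chi_A-\chi_B\equiv\sum_{a\in I_0}F_a^0,
\end{equation}
where each $F_a^0$ is of the form $\pm h_X$ with $X\in\mathcal X$ of order one. By Steps 1 and 2 and \eqref{eq:boxes}, each $X\in\mathcal X$ of order $j$ satisfies an identity
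\begin{equation}
\label{eq:self}
h_X=\sum_i\delta h_{X_i}+\sum_{i'}(g_{i'}-s_{i'}g_{i'})\quad\text{almost everywhere}.
\end{equation}
Both sums are finite, the $g_{i'}$ are polyhedral and the $s_{i'}$ are motions. The list of the $X_i\in\mathcal X$ contains $X$ exactly $2^j$ times, and its other entries have order larger than $j$. We fix one such identity for each $X$.

The items of stage $m$ will be of the form $\pm\delta^mh_X$. We cut such an item into the parts
\[
\pm\delta^{m+1}h_{X_i},\qquad\pm\delta^mg_{i'},\qquad\mp\delta^m(s_{i'}g_{i'}),
\]
according to \eqref{eq:self}. Each summand of each of the identities \eqref{eq:self}, with $g_{i'}$ and $-s_{i'}g_{i'}$ counted separately, defines a class. The classes which belong to other cylinders give zero parts. We let $\sigma_\ell:=s_{i'}$ for the class of $g_{i'}$, and $\sigma_\ell:=\Id$ for all other classes.

Since $\sigma_\ell^m\delta^mg_{i'}=\delta^m(s_{i'}g_{i'})$, the second and third parts cancel when we give them a common index. All other parts receive indices of their own. The parts of the first kind are the items of stage $m+1$.

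Let $x_j(m)$ be the number of items of order $j$ in stage $m$. Then
\[
x_j(m+1)\leq2^jx_j(m)+C\sum_{j'<j}x_{j'}(m),
\]
and induction on $j$ gives $x_j(m)\leq C2^{jm}$. As $j\leq k-2$, we have obtained an a.e.\ cascade of dimension $\Delta=k-2$.

\emph{Step 4: Boundary estimate.} Each part in stage $m$ is of the form $\pm\delta^mg$, with $g$ from a fixed finite set of polyhedral packets. For $r\leq2^{-m}$ we have
\[
\omega_r(\delta^mg)=2^{-mk}\omega_{2^mr}(g)\leq C2^{-m(k-1)}r.
\]
Hence $\mu_m(r)\leq C2^{-m}r$, and \eqref{eq:gauge} holds with $\phi(r)=r$. By Proposition \ref{prop:real} and \eqref{eq:start}, there is a $\phi$-trivial packet $h$ with $h=\chi_A-\chi_B$ almost everywhere.

\emph{Step 5: Conclusion.} The packet $h-\chi_A+\chi_B$ is $\phi$-regular and vanishes almost everywhere. The level sets of its positive and negative parts are $\phi$-regular null sets. We add disjoint translates of the former to $A$ and of the latter to $B$. This gives $\phi$-regular sets $A'\supset A$ and $B'\supset B$ such that $|A'\setminus A|=|B'\setminus B|=0$ and $\chi_{A'}-\chi_{B'}$ is $\phi$-trivial.

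By Lemma \ref{lem:flow}, $A'\approx B'$, say with pieces $A_i'$ and motions $\gamma_i$. Let $A_i$ be the interior of the $\phi$-regular set $A_i'\cap A\cap\gamma_i^{-1}B$. The sets $A_i$ are $\phi$-regular and disjoint, and they fill $A$ up to a null set. The sets $\gamma_iA_i$ are disjoint and fill $B$ up to a null set. As $A$ and $B$ are the closures of their interiors, they are the unions of the closures of these sets. The last assertion of the theorem follows from Remark \ref{rmk:Sob}. \qed

\section{Appendix: Rigidity of the Circle}
\label{sec:append}

We prove Theorem \ref{thm:rigid}. Both parts rest on measuring the jumps of the pieces across circles congruent to $\p A$. Let $A$ be the closed unit disk, and let $S_z$ be the unit circle with center $z$. For small $r>0$ and bounded measurable $f$ we define
\[
J_z(f):=\frac1r\int_0^r\int_{S^1}\big(f(z+(1-t)\xi)-f(z+(1+t)\xi)\big)\,d\xi\,dt.
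\]
We have $J_{\gamma z}(\gamma f)=J_z(f)$ for every isometry $\gamma$. The hypotheses of the theorem thus imply
\begin{equation}
\label{eq:J}
J_z(\chi_A)-J_z(\chi_B)=\sum_{i=1}^P\big(J_z(\chi_{A_i})-J_{\gamma_i^{-1}z}(\chi_{A_i})\big).
\end{equation}

\subsection{Pieces of finite perimeter}

\begin{proof}[Proof of Theorem \ref{thm:rigid} (i)]
For smooth $f$, integration along rays gives $|J_z(f)|\leq2\int_{(S_z)_r}|\nabla f|\,dx$. By mollification it follows that
\begin{equation}
\label{eq:JBV}
\limsup_{r\to0}|J_z(f)|\leq2|Df|(S_z)\quad\text{for all bounded }f\in BV(\R^2).
\end{equation}
In particular, $J_z(\chi_B)\to0$ for all $z$, and $J_z(\chi_A)\to0$ for $z\neq0$. On the other hand, $J_0(\chi_A)=2\pi$.

Let $d(z)\in\{0,1,\dots,\infty\}$ be the least number of factors $\gamma_i^{\pm1}$ needed to carry $0$ to $z$. For an integer $N\geq1$ put $u(z):=(1-d(z)/N)_+$. This function has finite support, $u(0)=1$ and $|u(z)-u(\gamma_iz)|\leq1/N$. Multiplying \eqref{eq:J} by $u(z)$ and summing, we get
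\[
\sum_zu(z)\big(J_z(\chi_A)-J_z(\chi_B)\big)=\sum_{i=1}^P\sum_z\big(u(z)-u(\gamma_iz)\big)J_z(\chi_{A_i}).
\]
Suppose that all $A_i$ have finite perimeter. Distinct circles meet in at most two points, and $|D\chi_{A_i}|$ has no atoms \cite{AFP}. Letting $r\to0$ and using \eqref{eq:JBV}, we obtain
\[
2\pi\leq\frac2N\sum_{i=1}^P\Per(A_i).
\]
This is false for large $N$.
\end{proof}

\subsection{Translations}

For part (ii) we make this argument quantitative. Let $K_z:=(S_z)_{2r}$. If the integrand of $J_z(\chi_X)$ is nonzero at $(t,\xi)$, then $z+(1-t)\xi\in(\p X)_{2r}$. Hence
\begin{equation}
\label{eq:JM}
|J_z(\chi_X)|\leq Cr^{-1}|(\p X)_{2r}\cap K_z|.
\end{equation}
We also have the elementary bounds
\begin{equation}
\label{eq:annuli}
|K_z\cap K_{z'}|\leq C\Big(\frac{r^2}{|z-z'|}+r^{3/2}\Big),\qquad|K_z\cap(\p B)_{2r}|\leq Cr^{3/2}.
\end{equation}
To see them, use polar coordinates about $z$ and fix the radius. If $Cr\leq|z-z'|\leq1$, membership in $K_{z'}$ confines the cosine of the angle with $z'-z$ to an interval of length $Cr/|z-z'|$ inside $[-\frac34,\frac34]$. If $|z-z'|\geq1$, or in the case of a strip of width $4r$, a cosine is confined to an interval of length $Cr$, and so the angle is confined to a set of measure $Cr^{1/2}$. For $|z-z'|\leq Cr$ the first bound is trivial.

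\begin{proof}[Proof of Theorem \ref{thm:rigid} (ii)]
Let $\gamma_i=\tau_{v_i}$. For $x\in\Z^P$ put $v(x):=\sum_ix_iv_i$, and let $\Lambda_N:=\{x\in\Z^P:|x|_\infty\leq N\}$. We take $N$ large, so that $M:=\#\Lambda_N\leq N^{2P}$. Constants may now depend on $P$, but not on $N$.

\emph{Step 1: Choice of the scale.} For $j=1,\dots,P+2$ let $\delta_j:=N^{-9Pj}$, and let $E_j\subset\Q^P$ be the span of all $x\in\Lambda_{2N}$ with $|v(x)|\leq\delta_j$. These spaces decrease, so $E_j=E_{j+1}$ for some $j\leq P+1$. We fix this $j$ and set
\[
r:=2N^{2P}\delta_{j+1},\qquad\varepsilon:=r/\delta_j+r^{1/2}\leq4N^{-7P}.
\]
Let $x\in\Lambda_{2N}$ with $|v(x)|\leq\delta_j$. Then $x$ is a combination of at most $P$ independent vectors $y\in\Lambda_{2N}$ with $|v(y)|\leq\delta_{j+1}$. By Cramer's rule, the coefficients are bounded by $P!\,(2N)^P$. For large $N$ this gives $|v(x)|\leq r/2$.

Each $x\in\Lambda_{2N}$ is therefore either \emph{near}, meaning $|v(x)|\leq r/2$, or \emph{far}, meaning $|v(x)|>\delta_j$. Let $H\geq1$ be the number of near vectors. We can divide $\Lambda_{2N}$ into at most $8^P$ boxes of $\ell^\infty$-diameter at most $N/2$, and one of these contains at least $8^{-P}H$ near vectors. Their differences satisfy $|v|\leq r\leq\delta_j$, so they are near as well. Hence $\Lambda_{N/2}$ contains at least $8^{-P}H$ near vectors.

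\emph{Step 2: Summation.} Let $u(x):=(1-|x|_\infty/N)_+$. We multiply \eqref{eq:J} at $z=v(x)$ by $u(x)$ and sum over $x\in\Z^P$. This gives
\begin{equation}
\label{eq:sum}
\sum_{x\in\Lambda_N}u(x)\big(J_{v(x)}(\chi_A)-J_{v(x)}(\chi_B)\big)\leq\frac1N\sum_{i=1}^P\sum_{x\in\Lambda_N}|J_{v(x)}(\chi_{A_i})|.
\end{equation}

\emph{Step 3: The left-hand side.} If $|z|\leq r/2$, the integrand of $J_z(\chi_A)$ is nonnegative, and it equals one for $t>r/2$. So $J_{v(x)}(\chi_A)\geq\pi$ for near $x$. By \eqref{eq:JM} and \eqref{eq:annuli}, we have $|J_{v(x)}(\chi_A)|\leq C\varepsilon$ for far $x$, and $|J_{v(x)}(\chi_B)|\leq C\varepsilon$ for all $x$. Since $u\geq\frac12$ on $\Lambda_{N/2}$, the left-hand side of \eqref{eq:sum} is at least $cH-CM\varepsilon$.

\emph{Step 4: The right-hand side.} Let $U$ be the union of the sets $K_{v(x)}\cap K_{v(x')}$ over all $x,x'\in\Lambda_N$ for which $x-x'$ is far. By \eqref{eq:annuli}, $|U|\leq CM^2r\varepsilon$. A point outside $U$ lies in $K_{v(x)}$ for at most $H$ values of $x\in\Lambda_N$. By \eqref{eq:JM}, the right-hand side of \eqref{eq:sum} is at most
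\[
\frac CN\Big(\frac Hr\sum_{i=1}^P|(\p A_i)_{2r}|+M^3\varepsilon\Big).
\]

\emph{Step 5: Conclusion.} We have $M^3\varepsilon\leq4N^{-P}$ and $r\geq N^{-9P(P+2)}$. For large $N$, Steps 3 and 4 therefore yield
\[
\sum_{i=1}^P|(\p A_i)_{2r}|\geq cNr\geq c\,r^{1-\frac1{9P(P+2)}}.
\]
As $r\to0$ when $N\to\infty$, this proves the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{Be} V. E. Bene\v s, \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}, Academic Press, 1965.

\bibitem{De} M. Dehn, Ueber den Rauminhalt, \emph{Math. Ann.} 55 (1901), 465--478.

\bibitem{DHK} L. Dubins, M. W. Hirsch and J. Karush, Scissor congruence, \emph{Israel J. Math.} 1 (1963), 239--247.

\bibitem{Ga} R. J. Gardner, Convex bodies equidecomposable by locally discrete groups of isometries, \emph{Mathematika} 32 (1985), 1--9.

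\bibitem{GMP} {\L}. Grabowski, A. M\'ath\'e and O. Pikhurko, Measurable circle squaring, \emph{Ann. of Math.} (2) 185 (2017), 671--710.

\bibitem{Ha} H. Hadwiger, \emph{Vorlesungen \"uber Inhalt, Oberfl\"ache und Isoperimetrie}, Springer, 1957.

\bibitem{L90} M. Laczkovich, Equidecomposability and discrepancy; a solution of Tarski's circle-squaring problem, \emph{J. Reine Angew. Math.} 404 (1990), 77--117.

\bibitem{L92} M. Laczkovich, Decomposition of sets with small boundary, \emph{J. London Math. Soc.} (2) 46 (1992), 58--64.

\bibitem{MU} A. S. Marks and S. T. Unger, Borel circle squaring, \emph{Ann. of Math.} (2) 186 (2017), 581--605.

\bibitem{MNP} A. M\'ath\'e, J. A. Noel and O. Pikhurko, Circle squaring with pieces of small boundary and low Borel complexity, arXiv:2202.01412.

\bibitem{RZZ} A. R\"uland, C. Zillinger and B. Zwicknagl, Higher Sobolev regularity of convex integration solutions in elasticity, arXiv:1610.02529.

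\bibitem{Ta} A. Tarski, Probl\`eme 38, \emph{Fund. Math.} 7 (1925), 381.

\bibitem{UVW} S. Unger, N. Varadarajan and F. Weilacher, $G_\delta$ circle squaring, arXiv:2601.19039.

\bibitem{Zy} V. B. Zylev, Equicomposability of equicomplementable polyhedra, \emph{Soviet Math. Dokl.} 6 (1965), 453--455.

\end{thebibliography}

\end{document}
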